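\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\sL}{\mathscr L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\bc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
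\newcommand{\ul}{\mathrm{ul}}
\newcommand{\fp}{\mathfrak p}
\allowdisplaybreaks

\begin{document}

\title[Derivation of the Lenard--Balescu equation]
{Poisson equation on Wasserstein space and derivation of the Lenard--Balescu equation from Newtonian particles with vanishing noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ Newtonian particles with a smooth mean-field interaction on a torus of side $L$, in dimension $d\geq3$. The positions are perturbed by Brownian motions of intensity $\kappa$. On the collisional time scale this is a slow-fast system whose slow component is driven only by the fluctuations of the fast empirical measure. We prove that, as $\kappa\to0$ with $L\geq1/\kappa$ and $N\geq L^M$, the empirical velocity distribution converges at rate $O(\kappa)$ to the solution of the non-linear Lenard--Balescu equation, for as long as that solution is smooth and Penrose stable. The noise may vanish like a negative power of $N$. The interaction need not be small and the data need not be close to equilibrium. The proof uses a Poisson equation on Wasserstein space in which the second derivative in the measure is retained, and estimates on the averaged coefficients that are uniform as the noise disappears.
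\end{abstract}

\maketitle

\section{Introduction and main result}

Fix $d\geq3$ and a real, even Schwartz function $V$ on $\R^d$. Let $\mathbb T_L^d=(\R/L\mathbb Z)^d$ and $V_L(y)=\sum_{z\in\mathbb Z^d}V(y+Lz)$. We study the following multi-scale system of $N$ particles in $\R^d\times\mathbb T_L^d$:
\begin{equation}\label{sde}
\left\{\begin{aligned}
\dd X^i_t&=-\sum_{j=1}^N\nabla V_L(Y^i_t-Y^j_t)\,\dd t,\\
\dd Y^i_t&=\frac1{\eps^2}X^i_t\,\dd t+\frac{\sqrt{2\kappa}}{\eps}\,\dd W^i_t,
\end{aligned}\right.
\qquad \eps:=\Big(\frac{L^d}{N}\Big)^{1/2}.
\end{equation}
Here $0<\kappa\leq1$, the $W^i$ are independent Brownian motions, and the initial pairs $(X^i_0,Y^i_0)$ are independent of them and of each other, with law $f_0(v)\dd v\otimes L^{-d}\dd y$. The velocities $X^i$ are slow and the positions $Y^i$ are fast. In the time $s=t/\eps^2$, \eqref{sde} is Newton's equation with pair potential $\eps^2V$ at density $\eps^{-2}$, plus a Brownian displacement of diffusivity $\kappa$. The drift of $X^i$ is a function of the fast empirical measure. For independent uniform positions it has mean zero and size $1/\eps$. We want the limit of
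$$
\mu^N_t:=\frac1N\sum_{i=1}^N\delta_{X^i_t}.
$$

Poisson equations are a standard tool for diffusion approximations \cite{PV}. For McKean--Vlasov equations we refer to \cite{BS,HLS}. Li, Wu and Xie \cite{LWX} allowed the coefficients to depend on the distribution of the fast motion. Their corrector solves a Poisson equation on Wasserstein space, and its derivative in the measure produces an additional drift. Later work includes \cite{LX,HLX,AO}, and the interplay between mean-field and diffusive limits is studied in \cite{DGP,GPSV}. In such limit theorems the fast distribution acts through its law of large numbers. For \eqref{sde} that contribution is zero, because homogeneous states are stationary for the mean-field equation. All the motion comes from the $N^{-1/2}$ fluctuations of the fast empirical measure, which in turn react on themselves at leading order.

This is the classical problem of collisional relaxation in a plasma. Lenard \cite{Le} and Balescu \cite{Ba} predicted in 1960 that, for $\kappa=0$, the limit solves a Landau-type equation whose kernel is screened by the dielectric function of the solution itself. A derivation from particles on the kinetic time scale $t=O(1)$ is a long-standing problem. Consistency results at vanishing kinetic times are in \cite{BPS} for the Landau equation and in \cite{Du} for the Lenard--Balescu equation, and the truncated two-particle correlation is analysed in \cite{VW}. Duerinckx and Saint-Raymond \cite{DS} treat a tagged particle in an equilibrium background up to microscopic times $N^r$ with $r$ small, whereas the kinetic scale is $r=1$. Duerinckx and Le Bihan \cite{DL} reach the kinetic scale for a tagged particle in a simplified version of the hierarchy. Kac-type systems converge to Landau equations \cite{FG}, but there the collision kernel is part of the model.

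We derive the non-linear Lenard--Balescu equation on the full kinetic time scale, with $\kappa\to0$. The noise does not act on the velocities and leaves no trace in the limit. The kernel, screening included, is generated by the Newtonian force. As far as we know, this is the first such derivation from a particle system. A small randomizing noise has been used in a similar spirit for the Euler equations \cite{OVY} and for a wave kinetic equation \cite{ST}.

To write the limit, put $\theta=k/|k|$ for $k\neq0$. The dielectric function of a measure $\mu$ on $\R^d$ is
\begin{equation}\label{diel}
D^\mu(k,z):=1-\hat V(k)\int\frac{\mu(\dd v)}{(\theta\cdot v-z)^2}
=1+\hat V(k)\int_0^\infty\omega\,\e^{\ii\omega z}\hat\mu(\omega\theta)\,\dd\omega,
\qquad \operatorname{Im}z>0.
\end{equation}
For a smooth density the last expression is continuous up to $\operatorname{Im}z=0$. The Lenard--Balescu equation reads
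\begin{equation}\label{LB}
\begin{aligned}
\partial_tf(v)&=\dv\int B^f(v,v')\big(f(v')\nabla f(v)-f(v)\nabla f(v')\big)\dd v',\\
B^f(v,v')&=\pi\int k\otimes k\,\frac{\hat V(k)^2\,\delta(k\cdot(v-v'))}{|D^f(k,\theta\cdot v)|^2}\,\frac{\dd k}{(2\pi)^d}.
\end{aligned}
\end{equation}
If $f_\theta$ is the density of $\theta\cdot v$ under $f$, then \eqref{LB} means $\partial_tf=\dv(A^f\nabla f-b^ff)$, where
\begin{equation}\label{Ab}
(A^f,b^f)(v):=\pi\int\hat V(k)^2|k|\,
\frac{\big(\theta\otimes\theta\,f_\theta(\theta\cdot v),\ \theta\,f_\theta'(\theta\cdot v)\big)}{|D^f(k,\theta\cdot v)|^2}\,\frac{\dd k}{(2\pi)^d}.
\end{equation}
It is the forward equation of the McKean--Vlasov equation
\begin{equation}\label{mkv}
\dd\bar X_t=\big(\dv A^{f_t}+b^{f_t}\big)(\bar X_t)\,\dd t+\sqrt{2A^{f_t}(\bar X_t)}\,\dd W_t,
\qquad f_t=\text{density of }\bar X_t .
\end{equation}

Our hypothesis is that the limit is smooth and satisfies the Penrose stability condition. The norms are defined at the end of this section.

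\medskip
\noindent{\bf (H):} $(f_t)_{t\in[0,T]}$ is a solution of \eqref{LB} consisting of probability densities, $\sup_{t\leq T}\|f_t\|_{2d+11,\,d+1}<\infty$, and for some $c_0>0$,
$$
|D^{f_t}(k,z)|\geq c_0\qquad\text{for all }t\in[0,T],\ k\neq0,\ \operatorname{Im}z\geq0 .
$$

\begin{theorem}\label{main}
There is an exponent $M$, depending only on $d$, with the following property. Assume {\bf (H)}. Then there is $C_T>0$ such that, whenever
$$
0<\kappa\leq1,\qquad L\geq1/\kappa,\qquad N\geq L^M,
$$
the solution of \eqref{sde} satisfies
\begin{equation}\label{rate}
\PP\Big(\sup_{t\in[0,T]}d_{\rm BL}(\mu^N_t,f_t)>C_T\,\kappa\Big)\leq\frac{C_T}{N}.
\end{equation}
In particular, for $j\leq N$, $t\leq T$ and bounded Lipschitz $\varphi$ on $(\R^d)^j$,
\begin{equation}\label{chaos}
\big|\E\varphi(X^1_t,\dots,X^j_t)-f_t^{\otimes j}(\varphi)\big|\leq C_{T,j}\,\|\varphi\|_{\rm BL}\,\kappa .
\end{equation}
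\end{theorem}

\begin{remark}
One may take $\kappa=1/L=N^{-1/M}$. The Brownian displacement of a particle while it crosses the range of the potential is then of order $N^{-1/(2M)}$. The condition $\kappa L\geq1$ says that phases of unit wavelength are randomized by the time the particle has gone around the torus. We do not optimize $M$. The proof does use the noise, and the purely Hamiltonian case $\kappa=0$ is not settled here.
\end{remark}

\begin{example}
(i) If $f_0$ is any probability density with $\|f_0\|_{2d+11,\,d+1}<\infty$ and $\inf_{k,z}|D^{f_0}(k,z)|>0$, then {\bf (H)} holds for some $T>0$. See Proposition \ref{local}.

(ii) Let $V$ be radial with $\hat V\geq0$, and let $\mathsf M$ be a Maxwellian. Suppose that $f_0=\mathsf M+\sqrt{\mathsf M}\,h_0\geq0$ has the mass, momentum and energy of $\mathsf M$, and that $h_0$ is small in $H^{2d+11}$. Duerinckx and Winter \cite[Theorem 1]{DW} construct a global solution $\mathsf M+\sqrt{\mathsf M}\,h_t$ with $h_t$ uniformly small in $H^{2d+11}$. Since $\mathsf M$ is Penrose stable, Theorem \ref{main} then holds for every $T$.
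\end{example}

The proof follows the corrector scheme of \cite{LWX}, combined with Khasminskii's time windows \cite{Kh}. Our frozen operator contains a second derivative in the measure. This term has order $1/N$ and is absent from the McKean--Vlasov generator, but here it supplies the whole limit. The resulting computation is a rigorous form of the fluctuation argument of physics \cite[\S51]{LP}, with resonances broadened as in \cite{Dup}.

The main obstacle is that $D^\mu$ becomes unbounded in weak topologies as $\kappa\to0$, while $\mu^N_t$ is atomic. A Gronwall argument in a weak metric would have constants blowing up as $\kappa\to0$. We therefore insert between $\mu^N$ and $f$ the solution $g$ of a linear equation whose coefficients are computed from the particles. We compare $\mu^N$ with $g$ in a weak norm, where the error is a negative power of $N$. We compare $g$ with $f$ in a strong norm, where averaging over the directions of $k$ recovers the lost derivatives. Such averaging is also central in \cite{DW}. We need it for lattice sums, and Lemma \ref{radon} shows that it holds uniformly when $\kappa L\geq1$.

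Section 2 solves the Poisson equation and studies the averaged coefficients. Section 3 contains the fluctuation estimates, and Section 4 the proof of Theorem \ref{main}. The Appendix deals with linear degenerate parabolic equations and local existence.

\medskip
\noindent{\bf Notations.}
We write $\jb v=(1+|v|^2)^{1/2}$, $\mu(\varphi)=\int\varphi\,\dd\mu$, $e_\xi(v)=\e^{-\ii\xi\cdot v}$ and $\hat\mu(\xi)=\mu(e_\xi)$. Put $\|\varphi\|_{\rm BL}=\|\varphi\|_\infty+\operatorname{Lip}\varphi$, and let $d_{\rm BL}$ be the dual distance. For integers $r,j\geq0$,
$$
\|g\|_{r,j}^2:=\sum_{|\alpha|\leq r}\int\jb v^{2j}|\partial^\alpha g|^2\dd v,\qquad
\|g\|_r:=\|g\|_{r,d},\qquad
\|A\|_{r,\ul}:=\sup_{v_0}\|A\|_{H^r(B(v_0,1))}.
$$
Since $\jb v^{1-d}\in L^2(\R^d)$,
\begin{equation}\label{decay}
|\hat g(\xi)|+|\nabla\hat g(\xi)|\leq C_r\jb\xi^{-r}\|g\|_r .
\end{equation}
For signed measures, $\|\mu\|_*:=\sup\{|\mu(\varphi)|:\varphi\in C_b^\infty,\ \|\varphi\|_{C_b^{d+6}}\leq1\}$. We fix $\ell:=2d+6$. Thus {\bf (H)} involves $\ell+5$ derivatives, and $\|\cdot\|_{C_b^{d+7}}\leq C\|\cdot\|_{\ell+1,\ul}$.

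Constants $C$ may depend on $d,V,T$ and the bounds in {\bf (H)}, but not on $\kappa,L,N$. Exponents $q$ depend only on $d$. Both may change from line to line.

\section{Poisson equation on Wasserstein space}

From now on $0<\kappa\leq1$ and $L\geq\max(2\pi,1/\kappa)$. Let
$$
\K:=\tfrac{2\pi}L\mathbb Z^d\setminus\{0\},\qquad
m_L:=L^{-d}\sum_{k\in\K}\delta_k,\qquad
\nu_L(\dd k):=\pi\hat V(k)^2|k|\,m_L(\dd k),
$$
and put $\sigma:=\kappa|k|$, $\gamma:=\kappa|k|^2$. For $k\in\K$ we have $\sigma\geq L^{-2}$ and $\gamma\geq L^{-3}$. Hence fixed powers of $a$ and of $|k|a$ can be absorbed by a factor $\e^{-c\gamma a}$ at the cost of a power of $L$, uniformly in $k$. We use this without comment.

\subsection{The frozen operator and its Poisson equation}

We first define the averaged coefficients. Let $P_\sigma(u)=\sigma/(\pi(u^2+\sigma^2))$. For a finite signed measure $\mu$ on $\R^d$ and $u\in\R$, set
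$$
p_k^\mu(u):=\int P_\sigma(\theta\cdot v-u)\,\mu(\dd v),\qquad
U_k^\mu(u):=\big(p_k^\mu(u),\ (p_k^\mu)'(u),\ D^\mu(k,u+\ii\sigma)-1\big).
$$
The map $\mu\mapsto U_k^\mu$ is linear. By \eqref{diel}, its Fourier transform in $u$ is
\begin{equation}\label{Uhat}
\hat U_k^\mu(\omega)=\big(1,\ \ii\omega,\ 2\pi\hat V(k)\,\omega_+\big)\,\e^{-\sigma|\omega|}\hat\mu(\omega\theta).
\end{equation}
Fix a smooth positive function $\varpi$ on $\R$, bounded together with all its derivatives, such that $\varpi(x)=1/x$ for $x\geq c_0^2/4$. Put $\Psi(U)=(\Psi_1,\Psi_2)(U):=\varpi(|1+U_3|^2)\,(U_1,U_2)$, and define $\bc^\mu_{\kappa,L}=(A^\mu_{\kappa,L},b^\mu_{\kappa,L})$ by
\begin{equation}\label{coef}
\begin{aligned}
A^\mu_{\kappa,L}(v)&:=\int\theta\otimes\theta\,\big(P_\sigma*\Psi_1(U_k^\mu)\big)(\theta\cdot v)\,\nu_L(\dd k),\\
b^\mu_{\kappa,L}(v)&:=\int\theta\,\big(P_\sigma*\Psi_2(U_k^\mu)\big)(\theta\cdot v)\,\nu_L(\dd k).
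\end{aligned}
\end{equation}
If $\mu\geq0$, then $A^\mu_{\kappa,L}\geq0$. We write
$$
\bar\sL^\mu\varphi:=\dv(A^\mu_{\kappa,L}\nabla\varphi)+b^\mu_{\kappa,L}\cdot\nabla\varphi .
$$
For smooth densities, \eqref{coef} also makes sense for $(\kappa,L)=(0,\infty)$, with $P_0=\delta_0$ and $m_\infty=(2\pi)^{-d}\dd k$. Under {\bf (H)}, $\bc^{f_t}_{0,\infty}$ is the pair \eqref{Ab}.

A probability measure $\mu$ is called \emph{stable} if
$$
\fp(\mu):=\inf\big\{|D^\mu(k,z)|:\ k\in\K,\ \operatorname{Im}z\geq\sigma/2\big\}\geq c_0/2 .
$$
For such $\mu$ the truncation $\varpi$ in \eqref{coef} is inactive.

On test functions $\psi(v)$, the $k$-th mode of the mean-field dynamics linearized at $\mu$ acts by
$$
\cA_k\psi:=-(\gamma+\ii k\cdot v)\psi-\ii\hat V(k)\,\mu(k\cdot\nabla\psi).
$$
The last term is a constant function of $v$. As in the theory of Landau damping (see \cite{MV}), this flow reduces to a Volterra equation, with kernel
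$$
K^\mu(a):=\hat V(k)|k|^2a\,\e^{-\gamma a}\hat\mu(ka),\qquad a\geq0 .
$$

\begin{lemma}\label{semi}
Let $\mu$ be stable and $k\in\K$.

(i) The solution of $x+K^\mu*x=y$ on $[0,\infty)$ is $x=y-G^\mu*y$, where $|G^\mu(a)|\leq CL^q\e^{-\gamma a/2}$.

(ii) For $\xi\in\R^d$, the solution of $\partial_a\psi_a=\cA_k\psi_a$, $\psi_0=e_\xi$, has the form $\psi_a=\int e_{\xi'}\Lambda_a(\dd\xi')$. The complex measure $\Lambda_a$ satisfies $|\Lambda_a|\leq\bar\Lambda_a$, where $\bar\Lambda_a$ does not depend on $\mu$ and
$$
\int\jb{\xi'}^2\bar\Lambda_a(\dd\xi')\leq CL^q\jb\xi^2\e^{-\gamma a/3}.
$$
\end{lemma}

\begin{proof}
(i) The resolvent kernel $G=G^\mu$ solves $G+K*G=K$, with $K=K^\mu$. By \eqref{diel}, the Laplace transform of $K$ is $\tilde K(\lambda)=D^\mu(k,\ii(\lambda+\gamma)/|k|)-1$. Stability gives $|1+\tilde K|\geq c_0/2$ for $\operatorname{Re}\lambda\geq-\gamma/2$. So $\tilde G=\tilde K/(1+\tilde K)$ is holomorphic there and $|\tilde G|\leq C|\tilde K|$. Since $|K(a)|\leq Ca\e^{-\gamma a}$, the Paley--Wiener theorem yields
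$$
\|\e^{\gamma a/2}G\|_{L^2}\leq C\|\e^{\gamma a/2}K\|_{L^2}\leq CL^q .
$$
The pointwise bound follows from $G=K-K*G$ and the Cauchy--Schwarz inequality.

(ii) With $c(a):=-\ii\hat V(k)\mu(k\cdot\nabla\psi_a)$, Duhamel's formula reads
\begin{equation}\label{psia}
\psi_a=\e^{-\gamma a}e_{\xi+ka}+\int_0^ac(a')\,\e^{-\gamma(a-a')}e_{k(a-a')}\,\dd a' .
\end{equation}
Inserting this in the definition of $c$, we find that the evolution is equivalent to
$$
c(a)+K*c(a)=-\hat V(k)\,k\cdot(\xi+ka)\,\e^{-\gamma a}\hat\mu(\xi+ka).
$$
By (i), $|c(a)|\leq CL^q\jb\xi\e^{-\gamma a/3}$. Formula \eqref{psia} defines $\Lambda_a$, and replacing $c$ by this bound defines $\bar\Lambda_a$.
\end{proof}

For $\Pi=N^{-1}\sum_j\delta_{(v_j,y_j)}$, consider the linear functionals
$$
\eta_k(\psi):=\sqrt N\int\e^{-\ii k\cdot y}\psi(v)\,\Pi(\dd v,\dd y).
$$
With $\mu$ as a parameter, the frozen operator acts on quadratic functions of $\Pi$ by
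\begin{equation}\label{L0}
\sL_0\big[\eta_k(\psi)\eta_{-k}(\chi)\big]:=\eta_k(\cA_k\psi)\eta_{-k}(\chi)+\eta_k(\psi)\eta_{-k}(\cA_{-k}\chi)+2\gamma\,\mu(\psi\chi),
\end{equation}
and by linear superposition. The last term is the contribution of the second derivative in $\Pi$.

\begin{theorem}\label{poisson}
Let $\mu$ be stable and finitely supported, and let $\chi$ be a finite linear combination of the $e_\xi$. Let $\psi_a$ and $\chi_a$ be the flows of $\cA_k$ and $\cA_{-k}$ started at $1$ and at $\chi$. Put
$$
\Phi:=\int_0^\infty\eta_k(\psi_a)\eta_{-k}(\chi_a)\,\dd a,\qquad
Q_k^\mu(\chi):=2\gamma\int_0^\infty\mu(\psi_a\chi_a)\,\dd a .
$$
Then $\Phi$ solves the Poisson equation
\begin{equation}\label{pe}
\sL_0\Phi=-\big[\eta_k(1)\eta_{-k}(\chi)-Q_k^\mu(\chi)\big].
\end{equation}
Moreover, for every $\xi\in\R^d$,
\begin{equation}\label{ident}
-\int\hat V(k)\,(k\cdot\xi)\,Q^\mu_k(e_\xi)\,m_L(\dd k)=\mu(\bar\sL^\mu e_\xi).
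\end{equation}
\end{theorem}

\begin{proof}
The integrals converge by Lemma \ref{semi}. We have
$$
\sL_0[\eta_k(\psi_a)\eta_{-k}(\chi_a)]=\partial_a[\eta_k(\psi_a)\eta_{-k}(\chi_a)]+2\gamma\mu(\psi_a\chi_a),
$$
and integration in $a$ gives \eqref{pe}.

We compute $Q_k^\mu$ by Plancherel's formula. For $u\in\R$ write
$$
Z=\theta\cdot v-u-\ii\sigma,\qquad D=1-\hat V\mu(Z^{-2}),\qquad P=P_\sigma(\theta\cdot v-u),\qquad p=p^\mu_k(u),
$$
so that $D=D^\mu(k,u+\ii\sigma)$ and $P=\sigma/(\pi|Z|^2)$. Take the Laplace transform of the equation for $\psi_a$ at $\lambda=-\ii|k|u$, and of the equation for $\chi_a$ at $\bar\lambda$. Solving for the constant terms gives
$$
\tilde\psi=\frac1{\ii|k|DZ},\qquad
\tilde\chi=\frac{\chi+c'}{-\ii|k|\bar Z},\qquad
c'=-\frac{\hat V}{\bar D}\,\mu\big(\theta\cdot\nabla(\chi/\bar Z)\big).
$$
Therefore
$$
Q_k^\mu(\chi)=\frac{2\gamma|k|}{2\pi}\int_\R\mu(\tilde\psi\tilde\chi)\,\dd u
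=\int_\R\Big[\frac{\mu(P\chi)}{D}-\frac{\hat V\,p}{|D|^2}\,\mu\big(\theta\cdot\nabla(\chi/\bar Z)\big)\Big]\dd u .
$$
Let $\varphi$ be the real or imaginary part of $e_\xi$, and take $\chi=\ii k\cdot\nabla\varphi$. Changing $k$ to $-k$ conjugates $Q_k^\mu(\ii k\cdot\nabla\varphi)$, so only real parts survive the sum over $k$. Now $\operatorname{Re}(\ii/\bar Z)=\pi P$ and $\operatorname{Re}(\ii/D)=\operatorname{Im}D/|D|^2$. Also $Z^{-2}=\partial_uZ^{-1}$ and $\operatorname{Im}Z^{-1}=\pi P$, whence $\operatorname{Im}D=-\pi\hat Vp'$. It follows that
$$
-\hat V\operatorname{Re}Q_k^\mu(\ii k\cdot\nabla\varphi)
=\pi\hat V^2|k|\int_\R\frac{p'\,\mu(P\,\theta\cdot\nabla\varphi)+p\,\mu\big(\theta\cdot\nabla(P\,\theta\cdot\nabla\varphi)\big)}{|D|^2}\,\dd u .
$$
By \eqref{coef}, the integral of the right side against $m_L$ is $\mu(\bar\sL^\mu\varphi)$. Since $\ii k\cdot\nabla e_\xi=(k\cdot\xi)e_\xi$, \eqref{ident} follows by linearity.
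\end{proof}

\subsection{Regularity of the averaged coefficients}

For a single $k$, the function $\Psi(U_k^g)$ has one derivative fewer than $g$. For stability we need coefficients with one derivative more than $g$. Each of the next two inequalities gains one derivative.

\begin{lemma}\label{radon}
Let $(\kappa,L)$ be as above or equal to $(0,\infty)$, and let $r\geq1$. With constants independent of $(\kappa,L)$,
\begin{align}
\int\|U_k^g\|^2_{H^r(\R)}\,\nu_L(\dd k)&\leq C_r\|g\|_r^2,\label{rad1}\\
\Big\|\int(P_\sigma*h_k)(\theta\cdot v)\,\nu_L(\dd k)\Big\|^2_{r+1,\ul}&\leq C_r\int\|h_k\|^2_{H^r(\R)}\,\nu_L(\dd k).\label{rad2}
\end{align}
\end{lemma}

\begin{proof}
Both follow from the inequality
\begin{equation}\label{carl}
\iint\jb\omega^2\e^{-2\sigma|\omega|}|h(\omega\theta)|^2\,\dd\omega\,\nu_L(\dd k)\leq C\|h\|^2_{H^d(\R^d)} .
\end{equation}
By Sobolev embedding, the sum over the unit cubes of a grid of $\sup|h|^2$ is at most $C\|h\|_{H^d}^2$. So it suffices to bound the left side of \eqref{carl} uniformly when $h$ is the indicator of a unit cube.

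Let $R$ be the distance from the cube to the origin. If $R\leq4\sqrt d$, use $\nu_L(\R^d)\leq C$. Otherwise the line $\R\theta$ meets the cube only if $k$ lies in a double cone $\mathcal C$ of aperture $C/R$. It then does so in a segment of bounded length on which $R\leq|\omega|\leq2R$. For $\lambda\geq1/L$, the lattice cells of the points of $\mathcal C\cap\{|k|\leq2\lambda\}$ lie in a cylinder of length $C\lambda$ and radius $C(\lambda/R+1/L)$. Hence
$$
m_L(\mathcal C\cap\{|k|\leq2\lambda\})\leq C\lambda\,(\lambda/R+1/L)^{d-1}.
$$
Summing over dyadic $\lambda$ and using the decay of $\hat V$, we get the bound
$$
CR^2\sum_\lambda\lambda^2\jb\lambda^{-2d}\Big(\frac{\lambda^{d-1}}{R^{d-1}}+\frac{\e^{-2\kappa\lambda R}}{L^{d-1}}\Big)
\leq C\Big(R^{3-d}+\frac1{\kappa^2L^{d-1}}\Big)\leq C,
$$
because $d\geq3$ and $\kappa L\geq1$. For $(\kappa,L)=(0,\infty)$ the second term is absent. This proves \eqref{carl}.

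Inequality \eqref{rad1} follows from \eqref{Uhat} and \eqref{carl} with $h=\jb\xi^r\hat g$.

For \eqref{rad2}, let $w$ be the function on the left, $|\alpha|\leq r+1$, and $\phi\in C_c^\infty(B(v_0,1))$. Then
$$
\Big|\int\partial^\alpha w\,\phi\,\dd v\Big|
\leq\iint\jb\omega^r|\hat h_k(\omega)|\cdot\jb\omega\,\e^{-\sigma|\omega|}|\hat\phi(-\omega\theta)|\,\dd\omega\,\nu_L(\dd k).
$$
Apply the Cauchy--Schwarz inequality, and then \eqref{carl} to the Fourier transform of $\phi(v_0-\cdot)$. The $H^d$ norm of that transform is at most $C\|\phi\|_{L^2}$, and \eqref{rad2} follows by duality.
\end{proof}

\begin{proposition}\label{reg}
Let $r\geq3$ and $K_0\geq1$.

(i) If $\|g\|_r,\|g'\|_r\leq K_0$, then, also for $(\kappa,L)=(0,\infty)$,
$$
\|\bc^g_{\kappa,L}\|_{r+1,\ul}\leq C_{r,K_0},\qquad
\|\bc^g_{\kappa,L}-\bc^{g'}_{\kappa,L}\|_{r+1,\ul}\leq C_{r,K_0}\|g-g'\|_r .
$$
Moreover $|D^g(k,z)-D^{g'}(k,z)|\leq C\|g-g'\|_3$ for $k\neq0$ and $\operatorname{Im}z\geq0$.

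(ii) There is $q_r$, depending only on $r$ and $d$, such that for all probability measures $\mu,\mu'$,
$$
\|\bc^\mu_{\kappa,L}\|_{r+1,\ul}\leq C_rL^{q_r},\qquad
\|\bc^\mu_{\kappa,L}-\bc^{\mu'}_{\kappa,L}\|_{r+1,\ul}+|\fp(\mu)-\fp(\mu')|\leq C_rL^{q_r}\|\mu-\mu'\|_* .
$$

(iii) If $\|g\|_{\ell+5}\leq K_0$, then for $|\alpha|\leq\ell+1$,
$$
|\partial^\alpha(\bc^g_{\kappa,L}-\bc^g_{0,\infty})(v)|\leq C_{K_0}\,\kappa\jb v .
$$
\end{proposition}

\begin{proof}
The function $\Psi$ is smooth, $\Psi(0)=0$, and its derivatives grow polynomially. Moser's product and composition inequalities \cite[Chapter 13, \S3]{Ta} therefore give, for $\|U\|_\infty,\|U'\|_\infty\leq S$ and $S\geq1$,
\begin{equation}\label{moser}
\|\Psi(U)-\Psi(U')\|_{H^r}\leq C_rS^{r+2}\Big(\|U-U'\|_{H^r}+\big(\|U\|_{H^r}+\|U'\|_{H^r}\big)\|U-U'\|_\infty\Big).
\end{equation}

(i) By \eqref{Uhat} and \eqref{decay}, $\|U_k^g\|_\infty\leq C\|g\|_3$ uniformly in $k$. Square \eqref{moser}, integrate against $\nu_L$, and use \eqref{rad1} and then \eqref{rad2}. This gives the Lipschitz bound, and $g'=0$ gives the first bound. The estimate on $D$ follows from \eqref{diel} and \eqref{decay}.

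(ii) We have $|\hat\mu|\leq1$, $|\hat\mu-\hat\mu'|(\xi)\leq C\jb\xi^{d+6}\|\mu-\mu'\|_*$ and $\sigma\geq L^{-2}$. By \eqref{Uhat}, the $H^r$ and $L^\infty$ norms of $U_k^\mu$ are bounded by a power of $L$. Those of $U_k^{\mu-\mu'}$ are bounded by such a power times $\|\mu-\mu'\|_*$. Conclude by \eqref{moser} and \eqref{rad2}. For $\fp$, use \eqref{diel} in the same way.

(iii) Write $U_{k,\sigma}$ for $U_k^g$, treating $\sigma\geq0$ as an independent parameter. From \eqref{Uhat}, \eqref{decay} and $1-\e^{-\sigma|\omega|}\leq\sigma|\omega|$ we get
$$
\|U_{k,\sigma}\|_{H^{\ell+3}}\leq C,\qquad
\|U_{k,\sigma}-U_{k,0}\|_{H^{\ell+2}}\leq C\sigma,\qquad
\|\nabla_kU_{k,0}\|_{H^{\ell+2}}\leq C/|k| .
$$
The same three bounds hold for $\Psi(U_{k,\sigma})$. In particular
$$
\|P_\sigma*\Psi(U_{k,\sigma})-\Psi(U_{k,0})\|_{C_b^{\ell+1}}\leq C\kappa|k| .
$$
So setting $\sigma=0$ in \eqref{coef} changes the coefficients by $O(\kappa)$ in $C_b^{\ell+1}$. What remains is the Riemann sum, with mesh $2\pi/L$, of
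$$
J(k,v)=\pi\hat V(k)^2|k|\,\big(\theta\otimes\theta\,\Psi_1(U_{k,0}),\ \theta\,\Psi_2(U_{k,0})\big)(\theta\cdot v).
$$
For $|\alpha|\leq\ell+1$, the function $\partial_v^\alpha J$ is continuous in $k$ and vanishes at $k=0$. It satisfies $|\nabla_k\partial_v^\alpha J|\leq C\jb v\jb k^{-d-1}$. Hence the sum differs from the integral by at most $C\jb v/L\leq C\kappa\jb v$.
\end{proof}

\section{Fluctuation estimates}

In this section we use the microscopic time $s=nt$, where $n:=\eps^{-2}=N/L^d$. Put $v_j(s)=X^j_{s/n}$, $y_j(s)=Y^j_{s/n}$ and $\mu_s=\mu^N_{s/n}$. We assume $N\geq L^M$ with $M=M(d)$ large. Define
$$
\zeta_s(k,\xi):=N^{-1/2}\sum_j\e^{-\ii k\cdot y_j(s)-\ii\xi\cdot v_j(s)},\qquad \rho_s(k):=\zeta_s(k,0).
$$
Thus $\zeta_s(k,\xi)$ is $\eta_k(e_\xi)$ evaluated along the process. Also $\zeta_s(0,\xi)=\sqrt N\hat\mu_s(\xi)$ and $|\zeta_s|\leq\sqrt N$. With independent Brownian motions $B_j$, system \eqref{sde} becomes
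$$
\dd y_j=v_j\dd s+\sqrt{2\kappa}\,\dd B_j,\qquad
\dd v_j=-N^{-1/2}\sum_{k\in\K}\ii k\,\hat V(k)\rho_s(k)\e^{\ii k\cdot y_j}\,\dd s .
$$
It\^o's formula gives, for $k\in\K\cup\{0\}$,
\begin{equation}\label{zeta}
\dd\zeta_s(k,\xi)=\Big[(k\cdot\nabla_\xi-\gamma)\zeta_s(k,\xi)-N^{-1/2}\sum_{k'\in\K}(k'\cdot\xi)\hat V(k')\rho_s(k')\zeta_s(k-k',\xi)\Big]\dd s+\dd\cM_s(k,\xi),
\end{equation}
where
$$
\dd\cM_s(k,\xi)=-\ii\sqrt{2\kappa/N}\,\sum_j\e^{-\ii k\cdot y_j-\ii\xi\cdot v_j}\,k\cdot\dd B_j .
$$
The brackets are
\begin{equation}\label{bracket}
\dd[\cM(k,\xi),\cM(-k,\xi')]_s=2\gamma\,\hat\mu_s(\xi+\xi')\,\dd s,
\end{equation}
which equals $2\gamma\,\dd s$ when the two martingales are conjugate. For $k\neq0$, the term $k'=k$ in \eqref{zeta} is $-\hat V(k)(k\cdot\xi)\hat\mu_s(\xi)\rho_s(k)$. We denote the other terms of the sum by
$$
\cR_s(k,\xi):=-N^{-1/2}\sum_{k'\in\K\setminus\{k\}}(k'\cdot\xi)\hat V(k')\rho_s(k')\zeta_s(k-k',\xi).
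$$
For $k=0$, \eqref{zeta} reads
\begin{equation}\label{slow}
\frac{\dd}{\dd s}\hat\mu_s(\xi)=-\frac1n\int\hat V(k)\,(k\cdot\xi)\,\rho_s(k)\zeta_s(-k,\xi)\,m_L(\dd k).
\end{equation}

Let $\Gamma_s:=\sum_{k\in\K}|k||\hat V(k)||\rho_s(k)|$. The processes $\Gamma_s$ and $\fp(\mu_s)$ are continuous. Introduce
$$
\vartheta:=\inf\{s\geq0:\ \Gamma_s\geq N^{1/16}\text{ or }\fp(\mu_s)\leq c_0/2\}\wedge nT,\qquad
\one_s:=\one_{\{\vartheta>0,\ s\leq\vartheta\}} .
$$
On $\{\one_s=1\}$, the measure $\mu_{s'}$ is stable and $\Gamma_{s'}\leq N^{1/16}$ for all $s'\leq s$. As $|\dot v_j|\leq N^{-1/2}\Gamma$, on this event we also have
\begin{equation}\label{freeze}
|v_j(s)-v_j(s')|\leq N^{-7/16}(s-s'),\qquad
|\hat\mu_s(\xi)-\hat\mu_{s'}(\xi)|\leq N^{-7/16}|\xi|(s-s').
\end{equation}
We write $Z\prec z$ if $\|Z\|_{L^p(\Omega)}\leq C_pL^qz$ for every $p<\infty$, uniformly in the times and frequencies involved. The exponent $q$ does not depend on $p$. This relation is compatible with products, by H\"older's inequality, and with deterministic sums and integrals, by Minkowski's inequality.

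The first lemma shows that the density fluctuations keep their central limit size over the whole kinetic time interval.

\begin{lemma}\label{apriori}
For $k\in\K$,
\begin{equation}\label{ap}
\one_s\zeta_s(k,\xi)\prec N^{1/16}\jb\xi,\qquad
\one_s\cR_s(k,\xi)\prec N^{-3/8}\jb\xi^2,\qquad
\one_s\rho_s(k)\prec1 .
\end{equation}
Moreover $\PP(\Gamma_\vartheta\geq N^{1/16})\leq C/N$.
\end{lemma}

\begin{proof}
Fix $s$ and put $\xi_{s'}=\xi+k(s-s')$. Applying \eqref{zeta} to $s'\mapsto\e^{-\gamma(s-s')}\zeta_{s'}(k,\xi_{s'})$ gives
\begin{equation}\label{duh}
\zeta_s(k,\xi)=w_s(k,\xi)-N^{-1/2}\int_0^s\e^{-\gamma(s-s')}\sum_{k'\in\K}(k'\cdot\xi_{s'})\hat V(k')\rho_{s'}(k')\zeta_{s'}(k-k',\xi_{s'})\,\dd s',
\end{equation}
where
$$
w_s(k,\xi)=\e^{-\gamma s}\zeta_0(k,\xi+ks)+\int_0^s\e^{-\gamma(s-s')}\,\dd\cM_{s'}(k,\xi_{s'}).
$$
Here $\zeta_0$ is a normalized sum of independent, centered, bounded variables. The stochastic integral has quadratic variation at most $1$. Hence $w_s(k,\xi)\prec1$.

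Using only $|\zeta|\leq\sqrt N$ in \eqref{duh}, we get
$$
\one_s|\zeta_s(k,\xi)|\leq|w_s(k,\xi)|+N^{1/16}\int_0^\infty\e^{-\gamma a}|\xi+ka|\,\dd a .
$$
This is the first bound in \eqref{ap}. It applies to both random factors in $\cR_s$, and $\sum_{k'}|k'||\hat V(k')|\leq CL^d$. The second bound follows.

Now take $\xi=0$ in \eqref{duh} and separate the term $k'=k$:
$$
\rho_s+\int_0^sK^{\mu_{s'}}(s-s')\rho_{s'}\,\dd s'=S_s,\qquad
S_s:=w_s(k,0)+\int_0^s\e^{-\gamma(s-s')}\cR_{s'}\big(k,k(s-s')\big)\,\dd s' .
$$
By the second bound, $\one_sS_s\prec1$. Fix $s_1$ and freeze the kernel at $\mu=\mu_{s_1}$. On $[0,s_1]$ we have $\rho+K^\mu*\rho=S+S'$, where
$$
S'_s=\int_0^s(K^\mu-K^{\mu_{s'}})(s-s')\,\rho_{s'}\,\dd s' .
$$
By \eqref{freeze}, $\one_{s_1}|K^\mu-K^{\mu_{s'}}|(a)\leq CN^{-7/16}a^2\e^{-\gamma a}(s_1-s')$. Together with the first bound, this gives $\one_{s_1}S'_s\prec N^{-3/8}(1+s_1-s)$. Lemma \ref{semi}(i), applied pathwise, yields
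$$
\one_{s_1}|\rho_{s_1}|\leq\one_{s_1}|S_{s_1}+S'_{s_1}|+CL^q\int_0^{s_1}\e^{-\gamma(s_1-s)/2}\,\one_{s_1}|S_s+S'_s|\,\dd s\prec1 .
$$
This is the third bound.

Consequently $\one_s\Gamma_s\prec1$, and also $\Gamma_0\prec1$. Take $M$ so large that $L^q\leq N^{1/32}$, and apply Markov's inequality with a large $p$. With probability at least $1-C/N$, we get $\Gamma_s\leq\frac12N^{1/16}$ at all $s\in N^{-10}\mathbb N\cap[0,\vartheta]$, including $s=0$.

With probability at least $1-C/N$ we also have $\sum_j|v_j(0)|\leq N^2$, and no $B_j$ oscillates by more than $N^{-4}$ on a subinterval of $[0,nT]$ of length $N^{-10}$. By \eqref{freeze}, the total displacement $\sum_j|y_j(s)-y_j(s')|$ is then at most $CN^{-3}$ whenever $s'\leq s\leq\vartheta$ and $s-s'\leq N^{-10}$. Thus
$$
|\Gamma_s-\Gamma_{s'}|\leq CN^{-1/2}N^{-3}\sum_k|k|^2|\hat V(k)|\leq CN^{-2}.
$$
So $\Gamma_\vartheta<N^{1/16}$ on these events, once $N$ is large.
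\end{proof}

Next we use the corrector to average the right side of \eqref{slow} over windows of length $\tau:=N^{1/4}$.

\begin{lemma}\label{window}
For $s_0\geq0$, $s_1=s_0+\tau$ and $k\in\K$,
$$
\one_{s_1}\Big[\frac1\tau\int_{s_0}^{s_1}\rho_s(k)\zeta_s(-k,\xi)\,\dd s-Q_k^{\mu_{s_0}}(e_\xi)\Big]\prec N^{-1/16}\jb k^2\jb\xi^2 .
$$
\end{lemma}

\begin{proof}
Take $\mu=\mu_{s_0}$ as the parameter in $\cA_{\pm k}$ and $\sL_0$. For $s\in[s_0,s_1]$, \eqref{zeta} can be written as
$$
\dd\zeta_s(k,\xi)=\big[\eta_k(\cA_ke_\xi)+\cR'_s(k,\xi)\big]\dd s+\dd\cM_s(k,\xi),
$$
where $\cR'_s=\cR_s-\hat V(k)(k\cdot\xi)(\hat\mu_s-\hat\mu)(\xi)\rho_s(k)$. By \eqref{freeze} and \eqref{ap}, $\one_s\cR'_s(k,\xi)\prec N^{-3/16}\jb\xi^2$.

For deterministic $\xi',\xi''$, abbreviate $\zeta'=\zeta(k,\xi')$ and $\zeta''=\zeta(-k,\xi'')$. Put
$$
\mathcal E(\xi',\xi''):=\frac1\tau\int_{s_0}^{s_1}\sL_0\big[\eta_k(e_{\xi'})\eta_{-k}(e_{\xi''})\big]\,\dd s,
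$$
where the integrand is evaluated along the process. It\^o's formula, \eqref{L0} and \eqref{bracket} give
\begin{align*}
\tau\,\mathcal E(\xi',\xi'')={}&\zeta'_s\zeta''_s\Big|_{s_0}^{s_1}
-\int_{s_0}^{s_1}\big[\cR'_s(k,\xi')\zeta''_s+\zeta'_s\cR'_s(-k,\xi'')\big]\dd s\\
&-2\gamma\int_{s_0}^{s_1}(\hat\mu_s-\hat\mu)(\xi'+\xi'')\,\dd s
-\int_{s_0}^{s_1}\big[\zeta''_s\,\dd\cM_s(k,\xi')+\zeta'_s\,\dd\cM_s(-k,\xi'')\big].
\end{align*}
On $\{\one_{s_1}=1\}$ we may insert the adapted factor $\one_s$ in each integral. We estimate the four terms by \eqref{ap}, \eqref{freeze} and the Burkholder--Davis--Gundy inequality. Up to the factor $\jb{\xi'}^2\jb{\xi''}^2$, they are respectively
$$
\prec N^{1/8},\qquad\prec\tau N^{-1/8},\qquad\prec\gamma\tau N^{-3/16},\qquad\prec(\gamma\tau)^{1/2}N^{1/16}.
$$
Hence
\begin{equation}\label{Ebound}
\one_{s_1}\mathcal E(\xi',\xi'')\prec N^{-1/16}\jb k^2\jb{\xi'}^2\jb{\xi''}^2 .
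\end{equation}

Let $\Lambda'_a$ and $\Lambda''_a$ be the measures of Lemma \ref{semi}(ii) that represent $\psi_a$ and $\chi_a$ in Theorem \ref{poisson}, for $\chi=e_\xi$. By \eqref{pe}, the quantity in square brackets in the statement equals
$$
-\frac1\tau\int_{s_0}^{s_1}\sL_0\Phi\,\dd s=-\int_0^\infty\!\!\iint\mathcal E(\xi',\xi'')\,\Lambda'_a(\dd\xi')\Lambda''_a(\dd\xi'')\,\dd a .
$$
On $\{\one_{s_1}=1\}$, the random measures $\Lambda'_a,\Lambda''_a$ are dominated by the deterministic measures of Lemma \ref{semi}(ii). Minkowski's inequality and \eqref{Ebound} finish the proof.
\end{proof}

We return to the kinetic time and define the residual
\begin{equation}\label{resid}
E_t(\varphi):=\mu^N_t(\varphi)-f_0(\varphi)-\int_0^t\mu^N_{t'}\big(\bar\sL^{\mu^N_{t'}}\varphi\big)\,\dd t' .
\end{equation}

\begin{proposition}\label{res}
We have $\sup_{t\leq\vartheta/n}|E_t(e_\xi)|\prec N^{-1/16}\jb\xi^3$.
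\end{proposition}

\begin{proof}
By independence, $E_0(e_\xi)\prec N^{-1/2}$. Divide $[0,nT]$ into consecutive windows of length $\tau$. Let $[s_0,s_1]$ be one of them. By \eqref{slow}, Lemma \ref{window} and \eqref{ident},
$$
\one_{s_1}\Big[\hat\mu_{s_1}(\xi)-\hat\mu_{s_0}(\xi)-\frac\tau n\,\mu_{s_0}(\bar\sL^{\mu_{s_0}}e_\xi)\Big]\prec\frac\tau n\,N^{-1/16}\jb\xi^3 .
$$
For $s$ in the window, \eqref{freeze} and Proposition \ref{reg}(ii) give
$$
\one_s\big|\mu_s(\bar\sL^{\mu_s}e_\xi)-\mu_{s_0}(\bar\sL^{\mu_{s_0}}e_\xi)\big|\leq CL^qN^{-3/16}\jb\xi^3 .
$$
There are at most $nT/\tau$ complete windows. So the sum of the absolute increments of $E(e_\xi)$ over those contained in $[0,\vartheta]$ is $\prec N^{-1/16}\jb\xi^3$. On the remaining part of $[0,nt]$, which is shorter than $\tau$, the same two references bound the increment pathwise by $N^{-3/16}|\xi|+CL^q\jb\xi^2\tau/n$.
\end{proof}

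\section{Proof of Theorem \ref{main}}

Since $d_{\rm BL}\leq2$, we may assume that $\kappa$ is small. Then $L$ and $N$ are large. The exponent $M$ will be increased finitely many times, in a way that depends only on $d$.

\medskip
\noindent{\it Step 1: a good event.}
By Lemma \ref{apriori}, Proposition \ref{res} and Markov's inequality, with probability at least $1-C/N$,
\begin{equation}\label{good}
\Gamma_\vartheta<N^{1/16},\qquad
\int\sup_{t\leq\vartheta/n}|E_t(e_\xi)|\,\jb\xi^{-d-4}\dd\xi\leq N^{-1/32}.
\end{equation}
We fix a realization satisfying \eqref{good}. The rest of the argument is deterministic. If $\varphi$ is smooth and supported in $B(0,2R)$ with $R\geq1$, Fourier inversion gives
\begin{equation}\label{Ephi}
|E_t(\varphi)|\leq CR^dN^{-1/32}\|\varphi\|_{C_b^{d+4}},\qquad t\leq\vartheta/n .
\end{equation}

Let $\bc_t=(A_t,b_t):=\bc_{\kappa,L}^{\mu^N_t}$ and $\bar\sL_t:=\bar\sL^{\mu_t^N}$. By Proposition \ref{reg}(ii), these coefficients are continuous in $t$ with values in $C_b^r$ for every $r$. Let $g$ solve the linear equation
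$$
\partial_tg=\dv(A_t\nabla g-b_tg),\qquad g_0=f_0 .
$$
By the Appendix, $g_t$ is a probability density. For fixed $L$ it is bounded in $\|\cdot\|_{\ell+5}$ and continuous in time in $\|\cdot\|_{\ell+3}$. Put
$$
\delta_t:=\|\mu^N_t-g_t\|_*,\qquad h_t:=g_t-f_t,\qquad\alpha_0:=\fra1{32(d+1)} .
$$

\medskip
\noindent{\it Step 2: comparison of $\mu^N$ with $g$.}
We claim that, if $t\leq\vartheta/n$ and $\|\bc_{t'}\|_{\ell+1,\ul}\leq K_0$ for all $0\leq t'<t$, then
\begin{equation}\label{weak}
\delta_t\leq C_{K_0}N^{-\alpha_0}.
\end{equation}
For $t=0$ the hypothesis is void.

Let $\varphi\in C_b^\infty$ with $\|\varphi\|_{C_b^{d+6}}\leq1$. Solve $(\partial_{t'}+\bar\sL_{t'})\varphi_{t'}=0$ backward from $\varphi_t=\varphi$. By \eqref{back}, $\varphi_{t'}$ is bounded in $C_b^{d+6}$ and $\partial_{t'}\varphi_{t'}$ in $C_b^{d+4}$, with constants depending on $K_0$. Also $f_0(\varphi_0)=g_t(\varphi)$.

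Let $\chi_R=\chi(\cdot/R)$, where $\chi$ is smooth, $0\leq\chi\leq1$, $\chi=1$ on $B(0,1)$, and $\chi$ is supported in $B(0,2)$. Differentiating $(\mu^N_{t'}-E_{t'})(\chi_R\varphi_{t'})$ with the help of \eqref{resid}, we obtain
$$
\mu^N_t(\chi_R\varphi)-f_0(\chi_R\varphi_0)
=E_t(\chi_R\varphi)-\int_0^tE_{t'}(\chi_R\partial_{t'}\varphi_{t'})\,\dd t'
+\int_0^t\mu^N_{t'}\big([\bar\sL_{t'},\chi_R]\varphi_{t'}\big)\,\dd t' .
$$
The commutator term is $O(1/R)$. Choose $R=N^{\alpha_0}$. By \eqref{Ephi}, the right side is $O(N^{-\alpha_0})$. Since $f_0$ has a finite first moment, $f_0(1-\chi_R)\leq C/R$. The case $\varphi=1$ therefore shows that $\mu_t^N(1-\chi_R)\leq CN^{-\alpha_0}$. We may thus remove the cutoff from the left side, and \eqref{weak} follows.

\medskip
\noindent{\it Step 3: comparison of $g$ with $f$.}
Let $q_\ell$ be as in Proposition \ref{reg}(ii), and take $M\geq(q_\ell+d+7)/\alpha_0$. Consider the conditions
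\begin{equation}\label{boot}
\delta_t\leq L^{-q_\ell-2},\qquad\|h_t\|_\ell\leq1 .
\end{equation}
At $t=0$ they hold strictly, by \eqref{weak}. Let $[0,t_*]$ be the largest subinterval of $[0,\vartheta/n]$ starting at $0$ on which they hold. For $t\leq t_*$, decompose
$$
\bc_t-\bc^{f_t}_{0,\infty}
=\big(\bc^{\mu^N_t}_{\kappa,L}-\bc^{g_t}_{\kappa,L}\big)
+\big(\bc^{g_t}_{\kappa,L}-\bc^{f_t}_{\kappa,L}\big)
+\big(\bc^{f_t}_{\kappa,L}-\bc^{f_t}_{0,\infty}\big).
$$
By Proposition \ref{reg}, the first difference is at most $CL^{-2}\leq C\kappa$ in $\|\cdot\|_{\ell+1,\ul}$, and the second is at most $C\|h_t\|_\ell$ in the same norm. The third is $O(\kappa\jb v)$, together with its derivatives up to order $\ell+1$. Since $\|\bc^{g_t}_{\kappa,L}\|_{\ell+1,\ul}\leq C$, the bound on the first difference also gives
\begin{equation}\label{cbound}
\|\bc_t\|_{\ell+1,\ul}\leq C,\qquad t\leq t_* .
\end{equation}
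Subtracting the equations for $g$ and $f$,
$$
\partial_th=\dv(A_t\nabla h-b_th)+\dv\big((A_t-A^{f_t})\nabla f-(b_t-b^{f_t})f\big).
$$
By \eqref{prod} and the bound on $\|f_t\|_{\ell+2,d+1}$, the last term has $\|\cdot\|_\ell$ norm at most $C(\kappa+\|h_t\|_\ell)$. By \eqref{cbound} and the energy estimate \eqref{energy},
$$
\frac{\dd}{\dd t}\|h_t\|_\ell^2\leq C\|h_t\|_\ell^2+C\kappa^2,\qquad h_0=0 .
$$
Hence $\|h_t\|_\ell\leq C\kappa$ on $[0,t_*]$. Step 2 and \eqref{cbound} give $\delta_t\leq CN^{-\alpha_0}\leq CL^{-q_\ell-d-7}$. For small $\kappa$, both inequalities in \eqref{boot} are therefore strict at $t_*$. By continuity $t_*=\vartheta/n$, and
\begin{equation}\label{final}
\delta_t\leq CL^{-q_\ell-d-7},\qquad\|h_t\|_\ell\leq C\kappa,\qquad t\leq\vartheta/n .
\end{equation}

\medskip
\noindent{\it Step 4: conclusion.}
By \eqref{final}, Proposition \ref{reg} and {\bf (H)},
$$
\fp(\mu^N_{\vartheta/n})\geq\fp(g_{\vartheta/n})-C\kappa\geq c_0-C\kappa>c_0/2 .
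$$
We also have $\Gamma_\vartheta<N^{1/16}$. Neither stopping condition is met at time $\vartheta$, so $\vartheta=nT$.

Finally, mollifying a bounded Lipschitz test function at scale $\kappa$ gives, for all $t\leq T$,
$$
d_{\rm BL}(\mu_t^N,f_t)\leq C\kappa+C\kappa^{-d-6}\delta_t+\|h_t\|_{L^1}\leq C\kappa .
$$
This proves \eqref{rate}. By exchangeability, $\E\varphi(X_t^1,\dots,X_t^j)$ differs from $\E(\mu^N_t)^{\otimes j}(\varphi)$ by at most $Cj^2\|\varphi\|_\infty/N$. Moreover
$$
|(\mu^N_t)^{\otimes j}(\varphi)-f_t^{\otimes j}(\varphi)|\leq j\,\|\varphi\|_{\rm BL}\,d_{\rm BL}(\mu^N_t,f_t).
$$
Since $1/N\leq\kappa$, \eqref{chaos} follows.\qed

\section{Appendix}

We use two classical facts due to Oleinik; see \cite[Section 3.2]{SV}. Let $A\geq0$ be a symmetric matrix field. First, for every symmetric matrix $S$ and every $l$,
\begin{equation}\label{ole}
|\operatorname{tr}(\partial_lA\,S)|^2\leq C\|\nabla^2A\|_\infty\operatorname{tr}(SAS).
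\end{equation}
Second, suppose that $\bc_t=(A_t,b_t)$ is continuous in $t$ with values in $C_b^r$ for every $r$. For $\varphi\in C_b^\infty$, the backward equation $\partial_{t'}\varphi_{t'}+\dv(A_{t'}\nabla\varphi_{t'})+b_{t'}\cdot\nabla\varphi_{t'}=0$ with $\varphi_t=\varphi$ has a unique solution in $C_b^\infty$. It obeys the maximum principle, and
\begin{equation}\label{back}
\sup_{t'\leq t}\|\varphi_{t'}\|_{C_b^r}\leq C\|\varphi\|_{C_b^r}.
\end{equation}
Here $r\geq2$, and $C$ depends only on $r$, $d$, $T$ and $\sup_{t'}\|\bc_{t'}\|_{C_b^{r+1}}$.

\begin{lemma}\label{lin}
Let $r\geq d+2$ and $j\geq0$, and denote by $(\cdot,\cdot)_{r,j}$ the scalar product of $\|\cdot\|_{r,j}$. For $\bc=(A,b)$,
\begin{equation}\label{prod}
\|\dv(A\nabla h-bh)\|_{r,j}\leq C\|\bc\|_{r+1,\ul}\|h\|_{r+2,j}.
\end{equation}
If moreover $A\geq0$, $\|\bc\|_{r+1,\ul}\leq K_0$ and $\|h\|_{r+2,j}<\infty$, then
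\begin{equation}\label{energy}
\big(h,\dv(A\nabla h-bh)\big)_{r,j}\leq C_{K_0}\|h\|_{r,j}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $w=\jb v^{2j}$, so that $|\nabla w|\leq Cw$. For $r'>d/2$ and $|\beta|+|\beta'|\leq r'$, the Sobolev product estimate on unit balls gives, after summation,
\begin{equation}\label{pr}
\|\partial^\beta a\,\partial^{\beta'}h\|_{L^2(w)}\leq C\|a\|_{r',\ul}\|h\|_{r',j}.
\end{equation}
This implies \eqref{prod}.

For $|\alpha|\leq r$ put $h_\alpha=\partial^\alpha h$, and let $\mathsf e_l$ be the unit multi-indices. Leibniz' rule gives
$$
\partial^\alpha\dv(A\nabla h-bh)=\dv(A\nabla h_\alpha)-b\cdot\nabla h_\alpha+\sum_l\alpha_l\operatorname{tr}\big(\partial_lA\,\nabla^2h_{\alpha-\mathsf e_l}\big)+H_\alpha .
$$
Each term of $H_\alpha$ is of one of two kinds. Either at most $r-1$ derivatives are distributed between $\nabla^2A$ and $\nabla h$, or at most $r$ derivatives are distributed between $\nabla b$ and $h$. By \eqref{pr}, $\|H_\alpha\|_{L^2(w)}\leq C\|h\|_{r,j}$.

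Multiply by $wh_\alpha$, integrate, and sum over $\alpha$. Let $\mathcal D=\sum_{|\alpha|\leq r}\int w\,A\nabla h_\alpha\cdot\nabla h_\alpha$. After integration by parts, the first term contributes at most $-\frac12\mathcal D+C\|h\|_{r,j}^2$, and the second at most $C\|h\|_{r,j}^2$. By \eqref{ole}, the third contributes at most $C\mathcal D^{1/2}\|h\|_{r,j}$, which is absorbed.
\end{proof}

Let $\bc_t$ be bounded in $\|\cdot\|_{r+1,\ul}$ with $A_t\geq0$, and let $g_0$ be a probability density with $\|g_0\|_{r,j}<\infty$, where $j\geq d$. Mollify the coefficients and the datum, and add a small multiple of the Laplacian. Estimate \eqref{energy} is uniform along this approximation. In the limit we obtain a solution of $\partial_tg=\dv(A_t\nabla g-b_tg)$ consisting of probability densities, with
\begin{equation}\label{exist}
\|g_t\|_{r,j}\leq\e^{Ct}\|g_0\|_{r,j}.
\end{equation}
If $r\geq d+4$, then \eqref{prod} shows that $g$ is Lipschitz in time in $\|\cdot\|_{r-2,j}$.

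Local existence for \eqref{LB} is proved in \cite{DW}. We include a short proof in the class used in {\bf (H)}.

\begin{proposition}\label{local}
Let $f_0$ be a probability density with $\|f_0\|_{2d+11,\,d+1}<\infty$ and $|D^{f_0}(k,z)|\geq2c_0>0$ for all $k\neq0$ and $\operatorname{Im}z\geq0$. Then {\bf (H)} holds for some $T>0$.
\end{proposition}

\begin{proof}
Let $r=2d+11$ and $f^{(0)}_t=f_0$. Define $f^{(i+1)}$ as the solution of the linear equation with coefficients $\bc_{0,\infty}^{f^{(i)}_t}$ and initial datum $f_0$. By Proposition \ref{reg}(i) and \eqref{exist}, there is $T>0$ such that $\|f^{(i)}_t\|_{r,d+1}\leq2\|f_0\|_{r,d+1}$ for all $i$ and all $t\leq T$. Proposition \ref{reg}(i) and Lemma \ref{lin}, both at order $r-2$, then give
$$
\|f_t^{(i+1)}-f_t^{(i)}\|^2_{r-2,d+1}\leq C\int_0^t\|f_{t'}^{(i)}-f_{t'}^{(i-1)}\|^2_{r-2,d+1}\,\dd t' .
$$
So $f^{(i)}$ converges to a solution $f$ of the equation with coefficients $\bc^{f_t}_{0,\infty}$. This solution is bounded in $\|\cdot\|_{r,d+1}$ and Lipschitz in time in $\|\cdot\|_{r-2}$. After decreasing $T$, the last assertion of Proposition \ref{reg}(i) gives $|D^{f_t}|\geq c_0$. The truncation $\varpi$ is then inactive, and $f$ solves \eqref{LB}.
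\end{proof}

\end{document}
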